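\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{On multiple ergodic averages along integer Cantor sets}
\author{Claude}
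\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cC$ be the set of non-negative integers whose base $b$ digits lie in a prescribed set containing $0$. We prove that the averages of $f_1(T_1^{P_1(n)}x)\cdots f_k(T_k^{P_k(n)}x)$ over $n\in\cC$ converge almost everywhere for bounded functions, commuting transformations and integer polynomials of distinct degrees. The dimension of $\cC$ may be arbitrarily small. We also obtain a multilinear Weyl inequality with a power saving for these averages.
\end{abstract}

\maketitle

\section{Introduction}

Let $T_1,\dots,T_k$ be commuting invertible measure preserving transformations of a probability space $(X,\mu)$, and let $P_1,\dots,P_k\in\Z[n]$. The associated multiple ergodic averages are
\[
\frac1M\sum_{n=1}^M f_1(T_1^{P_1(n)}x)\cdots f_k(T_k^{P_k(n)}x),\qquad f_j\in L^\infty(X).
\]
Bergelson \cite[Question 9]{Ber96} asked whether they converge almost everywhere. For $k=1$ this is Bourgain's theorem \cite{Bou}. Krause, Mirek and Tao \cite{KMT} treated the pair $(n,P(n))$ with $\deg P\ge2$ and $T_1=T_2$. Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} then gave a positive answer for all polynomials of distinct degrees.

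We study this question when the time $n$ is confined to integers with missing digits. Fix a base $b\ge3$ and a proper subset $D$ of $\{0,\dots,b-1\}$ with $0\in D$ and $|D|\ge2$. The \textbf{integer Cantor set} $\cC$ consists of the non-negative integers all of whose base $b$ digits belong to $D$. Kra and Shalom \cite{KS} studied the norm behavior of linear multiple averages along IP sets of this kind. Burgin, Fragkos, Lacey, Mena and Reguera proved a mean polynomial ergodic theorem \cite{B1} and a Szemer\'edi theorem \cite{B2} along $\cC$. Pointwise convergence was obtained by Brokering Pinilla, Iosevich and Krause \cite{BIK} for $k=1$ and $P_1(n)=n$, and they left the case of one nonlinear polynomial as an open problem. We know of no pointwise theorem along $\cC$ for general systems with $k\ge2$. Our main result settles Bergelson's question along $\cC$ for the same polynomial families as in \cite{KMPWW}.

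\begin{theorem}\label{main}
Let $P_1,\dots,P_k\in\Z[n]$ be non-constant polynomials of distinct degrees, and let $f_1,\dots,f_k\in L^\infty(X)$. Then
\[
\frac1{|\cC\cap[0,M]|}\sum_{n\in\cC\cap[0,M]}f_1(T_1^{P_1(n)}x)\cdots f_k(T_k^{P_k(n)}x)
\]
converges for almost every $x$ as $M\to\infty$. If every $T_j$ is totally ergodic, the limit is $\prod_j\int f_j\,d\mu$.
\end{theorem}

Remarks.
1. The set $\cC$ has about $M^{\log|D|/\log b}$ elements up to $M$, and this exponent can be arbitrarily small. For example, the averages of $f(T^nx)g(T^{n^2}x)$ converge almost everywhere along the integers whose decimal digits are all $0$ or $1$.

2. The substance of the theorem is the case $k\ge2$. We do not treat unbounded functions or polynomials of equal degrees.

3. The assumption $0\in D$ cannot be dropped. For $b=5$ and $D=\{1,3\}$, the parity of $n$ is the parity of its number of digits, and the averages of $(-1)^n$ diverge.

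The proof rests on an estimate at a single scale. Write $N=b^K$ and $\cC_K=\cC\cap[0,N)$. For a fixed $v\in\cC$ put
\[
\cA_K(f_1,\dots,f_k)=\E_{n\in vN+\cC_K}\prod_{j=1}^kf_j\circ T_j^{P_j(n)}.
\]
Let $\cQ_R$ be the set of rationals in $\T=\mathbb R/\Z$ with denominator at most $R$. The \textbf{major arcs} $\fM_d(R)$ consist of the points within $RN^{-d}$ of $\cQ_R$.

\begin{theorem}\label{weyl}
Let $P_1,\dots,P_k$ be as above, with degrees $d_j$. Let $2\le p_j<\infty$ and $\sum_j1/p_j<1$. Suppose that $d_i\ge2$, $R\ge1$, and that the spectral measure of $f_i$ with respect to $T_i$ vanishes on $\fM_{d_i}(R)$. Then
\[
\|\cA_K(f_1,\dots,f_k)\|_1\le CR^{-c}\prod_j\|f_j\|_{p_j},
\]
where $C,c>0$ depend only on $b,D,v$, the polynomials and the exponents.
\end{theorem}

For the full set of integers an inequality of this type is proved in \cite{KMPWW}. For exponential sums over $k$-th powers of integers with two allowed digits, the corresponding estimate is due to Green \cite{Gr}. The condition $d_i\ge2$ is necessary: for $b=3$ and $D=\{0,1\}$, the sums $\E_{n\in\cC_K}e^{2\pi in/3^l}$ are bounded away from zero uniformly in $l$ and $K$.

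We follow the general plan of the multilinear circle method \cite{KMT,KMPWW}. Its single scale input has to be rebuilt, because $\cC$ is not approximately invariant under shifts. We use Bergelson's PET induction \cite{Ber87}, but we resample one residue class of digit positions at a time, as Green does for exponential sums. The concatenation step follows Tao and Ziegler \cite{TZ}, Kuca \cite{Ku}, and Kravitz, Kuca and Leng \cite{KKL}. Degree lowering is due to Peluse \cite{Pe} and Peluse and Prendiville \cite{PP}. The linear polynomial needs separate treatment, since its large Fourier coefficients are not confined to major arcs. We remove it by coupling two copies of $n$ and conditioning on their digitwise difference.

Section \ref{s:red} reduces Theorem \ref{main} to Theorem \ref{weyl} and two maximal estimates, one for the width of the major arcs and one for their denominators. Theorem \ref{weyl} is proved in Sections \ref{s:exp}--\ref{s:deg}, and the maximal estimates in Sections \ref{s:width} and \ref{s:height}.

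We write $e(t)=e^{2\pi it}$, $\|t\|=\operatorname{dist}(t,\Z)$ and $Tf=f\circ T$. For a function $\fm$ on $\T$, the operator $\fm(T)$ is defined by the spectral theorem, so that $e(n\xi)$ corresponds to $T^n$. A \emph{system} is a probability space with commuting invertible measure preserving transformations. The constants $c,C>0$, and those implied by $\lesssim$, may change at each occurrence. They never depend on the system or on $K,R,W,\delta$. We always take $0<\delta\le1/2$, so that constant factors can be absorbed into $\delta^C$. For a sequence $(a_K)$ we put
\[
V^\rho(a_K)=\sup_K|a_K|+\sup_{K_0<K_1<\cdots}\Big(\sum_l|a_{K_{l+1}}-a_{K_l}|^\rho\Big)^{1/\rho}.
\]

\section{Decomposition and reduction}\label{s:red}

Dividing the digits by their greatest common divisor and rescaling the polynomials, we may assume $\gcd D=1$. We may also assume $P_j(0)=0$. If one polynomial is $an$, we replace its transformation by the $a$-th power. We can also add polynomials whose functions are identically $1$. So we assume from now on that
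\[
P_1(n)=n,\qquad 1=d_1<d_2<\dots<d_k,\qquad k\ge2,
\]
and we denote the leading coefficient of $P_j$ by $a_j$. Since $0\in D$ and $\gcd D=1$,
\begin{equation}\label{phi}
\varphi_K(\xi):=\E_{n\in\cC_K}e(n\xi)\quad\text{satisfies}\quad|\varphi_K(\xi)|\le\exp\Big(-c\sum_{l<K}\|b^l\xi\|^2\Big).
\end{equation}

Enumerate $\cC=\{v_0<v_1<\cdots\}$. The first $m|D|^K$ elements of $\cC$ form the union of the sets $v_ib^K+\cC_K$, $i<m$. Given $J$, every long initial segment of $\cC$ is such a union with $|D|^J\le m<|D|^{J+1}$, apart from a proportion at most $|D|^{-J}$. It is therefore enough to prove that, for each $v\in\cC$, the averages $\cA_K=\cA_K(f_1,\dots,f_k)$ converge almost everywhere to a limit independent of $v$. We fix $v$ and assume $|f_j|\le1$.

We quote two results. The second is the Ionescu--Wainger theorem \cite{IW} in the form proved for canonical fractions in \cite{KMPWW}, transferred from $\ell^p(\Z)$ by Calder\'on's principle.

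\begin{theoremA}[\cite{BIK}]
For $\rho>2$ and every $T$, we have $\|V^\rho(\E_{n\in\cC_K}T^nf)\|_2\lesssim_\rho\|f\|_2$.
\end{theoremA}

\begin{theoremB}[\cite{KMPWW}]
For every even integer $p\ge2$ there is $C_p$ with the following property. Let $R\ge2$, and let $\fm$ be a smooth function supported in $|\xi|\le R^{-C_p}$, with $L^p(\mathbb R)$ multiplier norm $\|\fm\|_{M_p}$. Then for every $\epsilon>0$ and every $T$, the operator with symbol $\sum_{\theta\in\cQ_R}\fm(\xi-\theta)$ has norm $\lesssim_{p,\epsilon}R^\epsilon\|\fm\|_{M_p}$ on $L^p(X)$.
\end{theoremB}

\begin{lemma}\label{linear}
For $Y\ge2$ we have
\begin{equation}\label{sq}
\sum_{K\ge0}|\varphi_K(\xi)|^2\max_{|y|\le Y}|1-e(yb^K\xi)|^2\lesssim\log Y.
\end{equation}
For every integer $u\ge0$, every $\alpha\in\T$ and every $\rho>2$,
\[
\big\|V^\rho\big(\E_{n\in ub^K+\cC_K}e(\alpha n)T^nf\big)\big\|_2\lesssim_\rho\log(2+u)\|f\|_2,
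\]
and the almost everywhere limit of these averages does not depend on $u$.
\end{lemma}

\begin{proof}
Let $w_K=\sum_{l<K}\|b^l\xi\|^2$ and $\ell=\lceil\log_bY\rceil+1$. We have $\|bt\|=b\|t\|$ whenever $\|t\|\le1/(2b)$. Hence the maximum in \eqref{sq} is $\lesssim\min(1,w_{K+\ell}-w_K)$. By \eqref{phi} the sum is $\lesssim\sum_K(e^{-2cw_K}-e^{-2cw_{K+\ell}})\le\ell$.

For $u=0$, apply Theorem A to the product of $T$ with the rotation by $\alpha$, and to the function $f(x)e(z)$. By \eqref{sq} and the spectral theorem, the differences between the averages for $u$ and for $0$ have square function $\lesssim\log(2+u)\|f\|_2$ in $L^2$.
\end{proof}

Fix a smooth even function $\eta$ with $1_{[-1/2,1/2]}\le\eta\le1_{[-1,1]}$. For small $\ve>0$ let
\[
E^j_{\theta,\ve}=\sum_{y\in\Z}\ve\hat\eta(\ve y)e(-\theta y)T_j^y,\qquad\Pi^j_{R,\ve}=\sum_{\theta\in\cQ_R}E^j_{\theta,\ve}.
\]
The symbol of $E^j_{\theta,\ve}$ is $\eta((\xi-\theta)/\ve)$. On every $L^p$, $1\le p\le\infty$,
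\begin{equation}\label{lip}
\|E^j_{\theta,\ve}\|\lesssim1,\qquad\|(e(-\theta s)T_j^s-1)E^j_{\theta,\ve}\|\lesssim\ve|s|.
\end{equation}
Define the major arc approximation
\[
\cA_K^{R,W}=\cA_K\big(f_1,\Pi^2_{R,WN^{-d_2}}f_2,\dots,\Pi^k_{R,WN^{-d_k}}f_k\big).
\]
The function $f_1$ is not projected. We will prove the following two estimates.

\begin{proposition}\label{width}
There are $c,C>0$ such that for all integers $2\le R\le W$ with $W$ large,
\[
\mu\Big\{\sup_{K\ge C\log W}|\cA_K^{R,2W}-\cA_K^{R,W}|>R^CW^{-c}\Big\}\lesssim R^CW^{-c}.
\]
\end{proposition}

\begin{proposition}\label{height}
Given $A\ge2$ and $\kappa>0$, there is $c>0$ such that for all large integers $R$ and $W=(2R)^A$,
\[
\Big\|\sup_{K\ge R^\kappa}|\cA_K^{2R,W}-\cA_K^{R,W}|\Big\|_1\lesssim R^{-c}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Choose an integer $A\ge2$ with $cA\ge C+1$, where $c,C$ come from Proposition \ref{width}. Replace $f_2,\dots,f_k$ by their projections one at a time. Theorem \ref{weyl} and Theorem B give $c_0>0$ such that
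\[
\|\cA_K-\cA_K^{R,R^A}\|_1\lesssim R^{-c_0}
\]
whenever $2\le R\le e^{\sqrt K}$ and $K$ is large. Let $\kappa=c_0/2$, and let $R_K$ be the largest power of two with $R_K^\kappa\le K$. The errors for $R=R_K$ are summable in $K$, so they tend to zero almost everywhere.

We pass from $(R,R^A)$ to $(2R,(2R)^A)$ by doubling the width $A$ times and then doubling $R$. By the two propositions and the Borel--Cantelli lemma, for almost every $x$ and all sufficiently large powers of two $R$,
\[
\sup_{K\ge R^\kappa}\big|\cA_K^{2R,(2R)^A}(x)-\cA_K^{R,R^A}(x)\big|\le R^{-c}.
\]
Summing over dyadic values below $R_K$ gives
\begin{equation}\label{approx}
\lim_{R\to\infty}\limsup_{K\to\infty}|\cA_K-\cA_K^{R,R^A}|=0\quad\text{almost everywhere},
\end{equation}
where $R$ runs over powers of two.

Now fix $R$ and $W$. Let $f_j^\theta$ be the projection of $f_j$ onto the eigenspace of $T_j$ with eigenvalue $e(\theta)$. By Birkhoff's theorem and summation by parts, almost everywhere $e(-\theta s)T_j^sE^j_{\theta,\ve}f_j\to f_j^\theta$ as $\ve\to0$, uniformly for $|s|\le C/\ve$. Hence, almost everywhere,
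\[
\cA_K^{R,W}=\sum_{\theta_2,\dots,\theta_k\in\cQ_R}\Big(\prod_{j\ge2}f_j^{\theta_j}\Big)\E_{n\in vN+\cC_K}e\Big(\sum_{j\ge2}\theta_jP_j(n)\Big)T_1^nf_1+o(1).
\]
The weight is periodic in $n$, so it is a finite combination of characters. By Lemma \ref{linear} the right side converges to a limit independent of $v$. With \eqref{approx} this proves convergence.

In the totally ergodic case only $\theta_2=\dots=\theta_k=0$ contributes. The average of $T_1^nf_1$ then tends to $\int f_1$, because $\varphi_K(\xi)\to0$ for irrational $\xi$.
\end{proof}

We will use the following \emph{localization} three times. Identify a box $\bB=\prod_j[0,M_j)$ with the system $\prod_j\Z/M_j\Z$, and let $\bB'=\prod_j[M_j/4,3M_j/4)$. For $x\in X$ put $f_x(y)=f(T^yx)$, where $T^y=\prod_jT_j^{y_j}$. Suppose an operator involves only shifts by at most $M_j/4$ in the $j$-th direction. Then its value at $y\in\bB'$ for the inputs $f_x$ equals its value at $T^yx$ for the inputs $f$.

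\section{Exponential sums}\label{s:exp}

Let $\fc$ denote complex conjugation. Let $y_1,\dots,y_s$ be independent random variables, and let $\Phi,g_1,\dots,g_s$ be $1$-bounded functions of them, with $g_i$ not depending on $y_i$. Applying Cauchy--Schwarz $s$ times gives the \emph{box inequality}
\begin{equation}\label{box}
\Big|\E\,\Phi\prod_ig_i\Big|^{2^s}\le\E\prod_{\sigma\in\{0,1\}^s}\fc^{|\sigma|}\Phi(y_1^{\sigma_1},\dots,y_s^{\sigma_s}),
\end{equation}
where $y_i^0,y_i^1$ are independent copies of $y_i$.

In Sections \ref{s:exp}--\ref{s:deg} we call $\theta$ \emph{$d$-major} if $\theta\in\fM_d(\delta^{-C})$. The constant $C$ will be increased a bounded number of times. We record two elementary facts.

\emph{Counting.} For a fixed integer $C_0$, the grid $\frac1{C_0N^d}\Z/\Z$ has $O(R^3)$ points in $\fM_d(R)$. Suppose that $S$ is $1$-bounded on this grid, and that for every $\delta$ the inequality $|S(\xi)|\ge\delta$ forces $\xi$ to be $d$-major. Then
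\begin{equation}\label{moment}
\sum_\xi|S(\xi)|^\ell\lesssim1\quad\text{for a sufficiently large constant }\ell.
\end{equation}

\emph{Linearization.} Let $\theta$ be $d$-major, and let $Q$ be a fixed integer polynomial of degree $d$. For $|n|\le CN$, the function $e(\theta Q(n))$ is the product of a function of period at most $\delta^{-C}$ and a smooth function of $n/N$ whose first two derivatives are $O(\delta^{-C})$. On this range it therefore equals $\sum_\beta c_\beta e(\beta n)$ with $\sum|c_\beta|\le\delta^{-C}$. In a lower bound of size $\delta^C$, we can thus replace it by a single character $e(\beta n)$.

Let $\zeta_l,\zeta_l'$ be independent and uniform on $D$, and put
\[
n=vN+\sum_{l<K}\zeta_lb^l,\qquad n'=vN+\sum_{l<K}\zeta_l'b^l.
\]
We allow conditioning on a variable $\omega$, which is either trivial or equal to $(\zeta_l-\zeta_l')_{l<K}$. Given $r$, split $n=vN+n_1+\dots+n_r$ according to the residue of the position $l$ modulo $r$. The $n_i$ are independent given $\omega$. Let $\tilde n_i$ be a copy of $n_i$ which is conditionally independent given $\omega$, and let $h_i=\tilde n_i-n_i$.

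A \emph{digit sum of modulus $r$} is a random variable $y_0+\sum_l\epsilon_lb^l$. Here $y_0$ is constant, $l$ runs over one residue class modulo $r$ in $[0,K)$, and the $\epsilon_l$ are independent integers with $|\E e(t\epsilon_l)|\le e^{-c\|t\|^2}$. The $n_i$ are digit sums. So are the $h_i$, because with probability at least $1/|D|$ the conditional law of $\zeta_l$ given $\omega$ is uniform on $D$. Moreover $h_1,\dots,h_r$ are independent, since they involve disjoint positions.

\begin{lemma}\label{lazy}
Let $B\ge2$ and $\tau>0$. For every $H=B^M$ there is an integer valued random variable $Z$ with $|Z|\lesssim_{B,\tau}H$ such that
\[
\max_z\PP(Z\equiv z\bmod H)\le H^{\tau-1},\qquad\E e(tZ)\ge\exp\Big(-C_{B,\tau}\sum_{l<M}\|B^lt\|^2\Big).
\]
\end{lemma}

\begin{proof}
Let $Z=\sum_{l<M}\epsilon_lB^l$, where the $\epsilon_l$ are independent with characteristic function $((3+\cos2\pi t)/4)^w$. For large $w$, each residue of $\epsilon_l$ modulo $B$ has probability at most $B^{\tau-1}$. The residue of $Z$ modulo $H$ and the values of $\epsilon_0,\dots,\epsilon_{l-1}$ determine $\epsilon_l$ modulo $B$. This gives the first inequality. The second is immediate.
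\end{proof}

Taking $B=b$ and using \eqref{phi}, we see that for every $\tau>0$ there is $\ell$ with
\begin{equation}\label{linmoment}
\sum_{\xi\in\frac1{C_0N}\Z/\Z}|\varphi_K(\xi)|^\ell\le C_0N\,\PP(Z\equiv0\bmod C_0N)\le C_0N^\tau.
\end{equation}

\begin{lemma}\label{multi}
Let $s\ge d\ge2$, and let $Y_1,\dots,Y_s$ be independent digit sums of modulus $r$. Let $Q$ be a real polynomial of total degree at most $d$ in which $y_1\cdots y_d$ has coefficient $\theta$. If $|\E e(Q(Y_1,\dots,Y_s))|\ge\delta$, then $\theta$ is $d$-major.
\end{lemma}

\begin{proof}
By \eqref{box}, $\E e(\theta U_1\cdots U_d)\ge\delta^{2^d}$, where $U_i$ is the difference of two independent copies of $Y_i$. Put $B=b^r$ and $L=\lfloor K/r\rfloor$. For some $0\le l_i<r$,
\[
0\le\E e(tU_i)\le\exp\Big(-c\sum_{l<L}\|b^{l_i}B^lt\|^2\Big).
\]
Let $\tau=1/(8d+8)$ and $M\le L$, and let $Z_1,\dots,Z_d$ be independent copies of the variable in Lemma \ref{lazy}. For $0\le u_i\le L-M$ we have $(\E e(tU_i))^C\le\E e(tb^{l_i}B^{u_i}Z_i)$. Jensen's inequality lets us make these replacements one at a time. With $\theta'=b^{l_1+\dots+l_d}\theta$, we obtain
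\begin{equation}\label{window}
\E e(\theta'B^uZ_1\cdots Z_d)\ge\delta^{C_1}\qquad\text{for all }0\le u\le d(L-M),
\end{equation}
where $C_1$ does not depend on $M$.

Fix $u$ and put $\beta=\theta'B^u$. Choose a reduced fraction $a/q$ with $q\le H=B^M$ and $|\beta-a/q|\le1/(qH)$. The product $y=Z_2\cdots Z_d$ is $O(H^{d-1})$, and it vanishes with probability $\lesssim H^{\tau-1}$. By the divisor bound, it takes each nonzero value with probability $\lesssim H^{d\tau-d+1}$. As $y$ runs over an interval of length $q/2$, the points $\beta y$ are $1/(2q)$-separated. On each such interval the large sieve gives
\[
\sum_y|\E e(\beta yZ_1)|^2\lesssim H\sum_z\PP(Z_1=z)^2\le H^\tau.
\]
There are $O(H^{d-1}/q)$ intervals, so \eqref{window} implies $\delta^{2C_1}\lesssim H^{(d+1)\tau}/q$.

Choose $M$ so that $H$ is comparable to $\delta^{-C_2}$, with $C_2$ large. If this requires $M>L$, the lemma is trivial. Otherwise $q\le H^{1/4}$. Thus $\theta'B^u=\rho_u+\beta_u$ in $\T$, with $\rho_u\in\cQ_{H^{1/4}}$ and $|\beta_u|\le1/H$. The rational $\rho_{u+1}-B\rho_u$ has denominator at most $H^{1/2}$ and lies within $(B+1)/H$ of an integer, so it vanishes in $\T$. Therefore $\beta_{u+1}=B\beta_u$ for all $u$, and $|\beta_0|\le B^{-d(L-M)}\lesssim H^dN^{-d}$. Hence $\theta'$ is $d$-major, and so is $\theta$.
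\end{proof}

From now on $Q_i$ denotes $P_j$ if $i=d_j$, and the monomial of degree $i$ otherwise.

\begin{lemma}\label{polyweyl}
If $\E_\omega|\E_{n|\omega}e(\sum_{i\le d}\alpha_iQ_i(n))|\ge\delta$, then $\alpha_i$ is $i$-major for $2\le i\le d$. The same holds if $n$ is replaced by $t+\sum_{l<K,\ l\text{ even}}\zeta_lb^l$, for a constant $t=O(N)$.
\end{lemma}

\begin{proof}
Split the variable into $d$ digit sums and apply \eqref{box} given $\omega$. This yields $\E e(d!\,a\alpha_dh_1\cdots h_d)\ge\delta^{2^d}$, where $a$ is the leading coefficient of $Q_d$. By Lemma \ref{multi}, $\alpha_d$ is $d$-major. Linearize $e(\alpha_dQ_d)$, which changes only $\alpha_1$, and use induction on $d$.
\end{proof}

\section{PET method}\label{s:pet}

Let $M_j=C_0N^{d_j}$, with $C_0$ so large that $|P_j(n)|\le M_j/10$ for all values of $n$. Let $G=\prod_j\Z/M_j\Z$, with standard generators $\be_j$. A \emph{form of type $I\subseteq\{1,\dots,k\}$} is an expression
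\begin{equation}\label{form}
\Lambda=\E_{x\in G}\E_\omega\E_{n|\omega}f_0(x,\omega)\,e\Big(\sum_{j\notin I}\xi_j(x)P_j(n)\Big)\prod_{j\in I}f_j(x+P_j(n)\be_j).
\end{equation}
All $f_j$ are $1$-bounded. The function $\xi_1$ takes values in $\T$, and $\xi_j$ takes values in $\frac1{M_j}\Z/\Z$ for $j\ge2$. We require $\omega$ to be trivial if $1\in I$.

Fix $m\ge2$ and write $\Delta_uf(x)=f(x+u\be_m)\overline{f(x)}$. A \emph{difference measure} on $\Z/M_m\Z$ is the law of the difference of two independent identically distributed variables. Such measures have non-negative Fourier coefficients and are closed under convolution. For a list of difference measures put
\[
[f]_{\nu_1,\dots,\nu_s}=\E_{x\in G}\E_{u_1\sim\nu_1,\dots,u_s\sim\nu_s}\Delta_{u_1}\cdots\Delta_{u_s}f(x).
\]
This is non-negative for $s\ge1$. When all $\nu_i$ are uniform it is the Gowers norm $\|f\|_{U^s}^{2^s}$ in the direction $\be_m$. Writing each $u_i$ as a difference and using \eqref{box}, we have for $1$-bounded functions $g_\sigma$
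\begin{equation}\label{gcs}
\Big|\E_{x,u}\prod_{\sigma\in\{0,1\}^s}g_\sigma(x+(\sigma\cdot u)\be_m)\Big|^{2^s}\le[g_0]_{\nu_1,\dots,\nu_s}.
\end{equation}

\begin{proposition}\label{gowers}
Let $\Lambda$ have type $I$, and let $m=\max I\ge2$. If $|\Lambda|\ge\delta$, then $\|f_m\|_{U^s}\ge\delta^C$ for some $s\ge2$ depending only on the polynomials.
\end{proposition}

The proof needs a concatenation lemma.

\begin{lemma}\label{concat}
Let $\mathcal L_\lambda$ be a nonempty list of difference measures depending on a random parameter $\lambda$, some of which are marked. There is a list $\mathcal L'$, depending on boundedly many independent copies $\lambda_i$ of $\lambda$, such that
\[
(\E[f]_{\mathcal L_\lambda})^C\le\E[f]_{\mathcal L'}\qquad\text{for all $1$-bounded }f.
\]
Each member of $\mathcal L'$ is either $\nu_{\lambda_i}$ with $\nu$ unmarked, or $\nu_{\lambda_i}*\nu_{\lambda_j}$ with $\nu$ marked and $i\ne j$. The shape of $\mathcal L'$ and the constant $C$ depend only on the numbers of marked and unmarked measures.
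\end{lemma}

\begin{proof}
Write $\mathcal L_\lambda=(\mathcal K_\lambda,\nu_\lambda)$ with $\nu$ marked. We first show
\begin{equation}\label{onestep}
(\E[f]_{\mathcal K_\lambda,\nu_\lambda})^C\le\E[f]_{\mathcal K_\lambda,\mathcal K_{\lambda'},\nu_\lambda*\nu_{\lambda'}}.
\end{equation}
Expand the left side using $a\sim\mathcal K_\lambda$ and $u\sim\nu_\lambda$. Remove the factor evaluated at $x$ by Cauchy--Schwarz, duplicating $(\lambda,a,u)$. Now fix $\lambda,\lambda',u,u'$. The factors involving neither $a$ nor $a'$ form a translate of $\Delta_{u-u'}f$ or of its conjugate. Every other factor is a function of $x+(\sigma\cdot a)\be_m$ or $x+(\sigma\cdot a')\be_m$ with $\sigma\ne0$. Apply \eqref{gcs} for the list $(\mathcal K_\lambda,\mathcal K_{\lambda'})$, if it is nonempty, and then Jensen's inequality. Since $u-u'$ has law $\nu_\lambda*\nu_{\lambda'}$, this proves \eqref{onestep}.

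We now use induction on the number of marked measures. On the right side of \eqref{onestep}, regard the convolution as unmarked. Fix $\lambda'$ and $a'\sim\mathcal K_{\lambda'}$. Apply the inductive hypothesis in $\lambda$ to the function $\Delta_{a'}f$ and the list $(\mathcal K_\lambda,\nu_\lambda*\nu_{\lambda'})$, and average over $a'$ and $\lambda'$. The only marked measures left untreated are those of $\mathcal K_{\lambda'}$. Fix all the copies of $\lambda$, and apply the inductive hypothesis in $\lambda'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gowers}]
Put $d=d_m$, $\bP_0=0$ and $\bP_j=P_j\be_j$. Write $\partial_iU(n)=U(n+h_i)-U(n)$ and $\partial_S=\prod_{i\in S}\partial_i$. Call a vector polynomial in $n,h_1,\dots,h_t$ \emph{admissible} if it has the form
\[
U=\sum_{S\in\cS}\partial_S(\bP_m-\bP_{w(S)}),\qquad w(S)\in(I\cup\{0\})\setminus\{m\},
\]
where $\cS$ is a family of subsets of $\{1,\dots,t\}$ with at least one member of size less than $d$. Degrees will always refer to the variable $n$. The degree of $U$ is $d-\min_{S\in\cS}|S|\ge1$.

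\emph{The differencing step.} Suppose that
\begin{equation}\label{state}
\Big|\E f_m(y)\prod_\alpha g_\alpha\big(y-U_\alpha(n,h_1,\dots,h_t)\big)\Big|\ge\delta^C.
\end{equation}
Here $y$ is uniform on $G$, the $U_\alpha$ are admissible, and the $1$-bounded functions $g_\alpha$ may depend on $\omega,h_1,\dots,h_t$. Choose a \emph{pivot} $\beta$ with $\deg U_\beta\ge2$, and substitute $x=y-U_\beta(n)$. Apply Cauchy--Schwarz, duplicating $n_{t+1}$ and holding all other variables fixed. This removes the factors for which $U_\alpha-U_\beta$ does not depend on $n$. In the new variable $y=x+U_\beta(n+h_{t+1})$ we obtain \eqref{state} again, with the polynomials
\[
U_\alpha+\partial_{t+1}U_\alpha,\qquad U_\alpha+\partial_{t+1}U_\beta,\qquad\partial_{t+1}U_\beta,
\]
where $\alpha$ runs over the factors not removed. All of them are admissible.

The form $\Lambda$ has the shape \eqref{state} with $t=0$, except that the factor $f_0$ carries a polynomial phase in $n$ with coefficients depending on $x$. We first make $d_k$ steps with this factor as pivot, retaining the differenced phase each time. Its polynomial becomes $U_\beta+\partial_{t+1}U_\beta$, which is admissible of degree $d$. After these steps the phase does not depend on $n$, and we have \eqref{state} exactly.

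\emph{Termination.} We continue with pivots of maximal degree, as long as that degree is at least $2$. The \emph{positions} of the factors are $U_\beta$ for $f_m$, and $U_\beta-U_\alpha$ for $g_\alpha$. Let $w_i$ be the number of distinct leading coefficients of positions of degree $i$.

A step replaces each non-constant position $V$ by $V(n)$ and $V(n+h_{t+1})$, so it preserves $(w_d,\dots,w_1)$. If the new positions do not all have the same degree, take a position of minimal degree as the next pivot. Otherwise take any factor whose new polynomial $U_\alpha$ has maximal degree. In both cases the pivot has a position of minimal degree and a polynomial of maximal degree. Subtracting its position from all positions decreases $(w_d,\dots,w_1)$ lexicographically. So after a bounded number $t$ of steps, every $U_\alpha$ has degree $1$.

The procedure is purely formal. We may therefore choose the modulus in advance to be $r=t+s$, where $s$ is the final number of factors $g_\alpha$. By repeating a polynomial with the factor $1$, we may assume $s\ge2$.

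\emph{The linear case.} An admissible polynomial of degree $1$ equals $c_\alpha(h)n\be_m$ plus a function of $h$, where
\[
c_\alpha(h)=d!\,a_m\sum_{S\in\cS_\alpha,\ |S|=d-1}\ \prod_{i\in S}h_i
\]
and the sum is nonempty. Number the factors $\alpha=1,\dots,s$, and substitute $y=x+\sum_\alpha c_\alpha(h)n_{t+\alpha}\be_m$. Then the factor $g_\alpha$ does not depend on $n_{t+\alpha}$, and \eqref{box} gives
\[
\E_\lambda[f_m]_{\nu_{1,\lambda},\dots,\nu_{s,\lambda}}\ge\delta^C.
\]
Here $\lambda=(\omega,h_1,\dots,h_t)$, and $\nu_{\alpha,\lambda}$ is the conditional law of $c_\alpha(h)h_{t+\alpha}$ given $\lambda$.

We have $\E_\lambda\hat\nu_{\alpha,\lambda}(\xi)=\E e(\xi c_\alpha(h)h_{t+\alpha})$. By Lemma \ref{multi} and \eqref{moment}, there is a power of two $\ell$ with $\sum_\xi(\E_\lambda\hat\nu_{\alpha,\lambda}(\xi))^\ell\lesssim1$ for every $\alpha$. Apply Lemma \ref{concat} $\log_2\ell$ times, marking all measures each time. We obtain $\E[f_m]_{\mathcal L}\ge\delta^C$, where each member of $\mathcal L$ is a convolution $\nu_{\alpha,\lambda_{i_1}}*\dots*\nu_{\alpha,\lambda_{i_\ell}}$ with distinct indices.

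The density of such a convolution relative to uniform measure is at most the sum of its Fourier coefficients. That sum has expectation $O(1)$. By Markov's inequality, there is a choice of parameters for which $[f_m]_{\mathcal L}\ge\delta^C$ and all the densities are at most $\delta^{-C}$. Finally, $[f]_{\nu,\mathcal K}=\E_{u\sim\nu}[\Delta_uf]_{\mathcal K}$ is an average of non-negative terms. So we can replace the measures by uniform measure one at a time, losing $\delta^{-C}$ each time.
\end{proof}

\section{Degree lowering method}\label{s:deg}

An \emph{$m$-character} is a $1$-bounded function $\chi$ on $G$ satisfying $\chi(x+u\be_m)=e(u\xi(x))\chi(x)$ for all $u$, where $\xi(x)\in\frac1{M_m}\Z/\Z$. If $f_m$ is an $m$-character, a form of type $I\ni m$ is also a form of type $I\setminus\{m\}$, with $f_0$ replaced by $f_0\chi$.

For $m\in I$ we can write $\Lambda=\E_yf_m(y)F_m(y)$. The \emph{dual function} is $F_m=\E_{\omega,n}\Phi_{\omega,n}$, where $\Phi_{\omega,n}(y)$ is the integrand of \eqref{form} without $f_m$, evaluated at $x=y-P_m(n)\be_m$. If $|\Lambda|\ge\delta$, replacing $f_m$ by $\overline{F_m}$ gives a form equal to $\|F_m\|_2^2\ge\delta^2$.

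\begin{proposition}\label{lower}
Let $\Lambda$ have type $I$, and let $|\Lambda|\ge\delta$.

\textup{(a)} There is $x$ with $f_0(x,\cdot)\not\equiv0$ such that $\xi_j(x)$ is $d_j$-major for all $j\notin I$ with $j\ge2$.

\textup{(b)} If $m=\max I\ge2$, then $f_m$ can be replaced by an $m$-character so that $|\Lambda|\ge\delta^C$.
\end{proposition}

Part (a) has a stronger form. Applying it to a restriction of $f_0$ shows that the points where the conclusion fails, for a larger $C$, contribute less than $\delta/2$ to $\Lambda$. By pigeonholing, we can then restrict $f_0$ to a set on which these $\xi_j$ are constant and major, keeping $|\Lambda|\ge\delta^C$. We call this \emph{freezing} the frequencies.

\begin{proof}
We use induction on $I$. For $I=\emptyset$, part (a) is Lemma \ref{polyweyl}.

\emph{The case $I=\{1\}$.} For $2\le m\le k$, we consider
\[
\big|\E f_0(x)f_1(x+n\be_1)e(\alpha n+\Psi_x(n))\big|\ge\delta,\qquad\Psi_x=\sum_{j=2}^m\xi_j(x)P_j,
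\]
where $\alpha$ is a constant and the $\xi_j$ are lifted to real numbers. It suffices to show that $\xi_m(x)$ is $d_m$-major for some $x$ with $f_0(x)\ne0$. We can then freeze $\xi_m$, linearize it, and pass to $m-1$.

Put $d=d_m$. Write $n=t+u$, where $u$ consists of the digits $\zeta_lb^l$ in even positions. Substitute $z=x+t\be_1$, and remove $f_1$ by Cauchy--Schwarz, duplicating $t$. Fixing $z$ and one copy $t_0$ of $t$, we find $x$ with $f_0(x)\ne0$ and
\[
\E_t\big|\E_ue\big(\Psi_x(t_0+u)-\Psi_{z-t\be_1}(t+u)\big)\big|\ge\delta^2.
\]
Expand the phase in the basis $Q_i(y)$, where $y=t+u$. The term $\Psi_{z-t\be_1}(y)$ affects only coefficients with $i\ge2$. So the coefficient $\gamma(t)$ of $Q_1(y)=y$ is that of $\Psi_x(y+t_0-t)$. By Taylor's formula, $\gamma$ is a polynomial of degree at most $d-1$, and its coefficient of $t^{d-1}$ is $\pm d\,a_m\xi_m(x)$.

For a set of $t$ of probability at least $\delta^2/2$, the inner average is at least $\delta^2/2$. For these $t$, Lemma \ref{polyweyl} shows that the coefficient of $Q_i$ is $i$-major for every $i\ge2$. By pigeonholing, these coefficients are constant up to $c\delta^2N^{-i}$ on a set of $t$ of probability at least $\delta^C$. Linearizing and squaring, we find $\beta$ such that
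\[
\E_{t,u,u'}e\big((\gamma(t)+\beta)(u-u')\big)\ge\delta^C,
\]
where $u'$ is an independent copy of $u$. Split each of $t,u,u'$ into $d-1$ digit sums of modulus $2(d-1)$. The phase has total degree at most $d$, and the coefficient of $t_1\cdots t_{d-1}u_1$ is $\pm d!\,a_m\xi_m(x)$. Lemma \ref{multi} finishes this case.

\emph{The case $m=\max I\ge2$.} Assume (a) for $I\setminus\{m\}$. It suffices to prove (b), since (a) for $I$ then follows. Let $F=F_m$. By Proposition \ref{gowers}, some Gowers norm of $F$ is at least $\delta^C$. We claim that for $s\ge1$,
\begin{equation}\label{drop}
\|F\|_{U^{s+2}}\ge\delta\quad\Longrightarrow\quad\|F\|_{U^{s+1}}\ge\delta^C.
\end{equation}
Iterating this gives $\|F\|_{U^2}\ge\delta^C$. Choose a largest Fourier coefficient of $F$ on each line in the direction $\be_m$. This produces an $m$-character $\chi$ with $|\E F\chi|\ge\delta^C$, which is (b).

To prove \eqref{drop}, write $x=(x',x_m)$. For $h\in(\Z/M_m\Z)^s$ put $\Delta_h=\Delta_{h_1}\cdots\Delta_{h_s}$ and $\Sigma h=h_1+\dots+h_s$. There are frequencies $\psi(x',h)\in\frac1{M_m}\Z/\Z$, and a set $\cH$ of pairs $(x',h)$ of density at least $\delta^C$, such that
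\[
|\E_{x_m}\Delta_hF(x)e(\psi(x',h)x_m)|\ge\delta^C\quad\text{on }\cH.
\]
Hence $\E_{x,h}\Delta_hF(x)\chi_h(x)\ge\delta^C$, where $\chi_h$ is an $m$-character with frequency $\psi(x',h)$ that vanishes off $\cH$.

In $\Delta_hF$, expand only the factor $F(x+\Sigma h\,\be_m)$ as an average of $\Phi_{\omega,n}$. Every other factor is independent of some $h_i$. By \eqref{box} in the variables $h_i$,
\[
\E_{h^0,h^1}\E_{x,\omega,n}\prod_{\sigma\in\{0,1\}^s}\fc^{|\sigma|}\big(\Phi_{\omega,n}(x+\Sigma h^\sigma\be_m)\chi_{h^\sigma}(x)\big)\ge\delta^C.
\]
For fixed $h^0,h^1$, the inner average is a form of type $I\setminus\{m\}$. Its $m$-th frequency is $\sum_\sigma(-1)^{|\sigma|}\psi(x',h^\sigma)$, and its function $f_0$ vanishes unless $(x',h^0)\in\cH$. Freeze this frequency and pigeonhole. We get a set of triples $(x',h^0,h^1)$ of density at least $\delta^C$ on which $(x',h^0)\in\cH$ and the frequency has one fixed value.

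Now fix $h^1$. On a subset of $\cH$ of density at least $\delta^C$ we have $\psi=\sum_{i=1}^s\psi_i$, where $\psi_i(x',h)$ does not depend on $h_i$. By positivity,
\[
\delta^C\le\E_{x',h}\Big|\E_{x_m}\Delta_hF(x)e\Big(x_m\sum_i\psi_i\Big)\Big|^2=\E_{x,h,h_0}\Delta_{h_0}\Delta_hF(x)\,e\Big(h_0\sum_i\psi_i\Big).
\]
Every factor except $F(x+(h_0+\Sigma h)\be_m)$ is independent of one of $h_0,\dots,h_s$. A last application of \eqref{box} proves \eqref{drop}.
\end{proof}

\begin{proposition}\label{inverse}
Let $f_1,\dots,f_k$ be $1$-bounded functions on $G$ such that $\|\cA_K(f_1,\dots,f_k)\|_{L^1(G)}\ge\delta$. For each $i\ge2$ there is a $d_i$-major $\theta\in\frac1{M_i}\Z/\Z$ with
\[
\E_{x'}|\E_{x_i}f_i(x)e(-\theta x_i)|^2\ge\delta^C,
\]
where $x'$ denotes the coordinates other than $x_i$.
\end{proposition}

\begin{proof}
Consider a form of type $\{i,\dots,k\}$ with $|\Lambda|\ge\delta^C$, in which $\xi_1$ is constant if $i\ge2$. Apply Proposition \ref{lower}(b) for $m=k,\dots,i+1$, and then freeze the frequencies. We obtain constants $\theta_j$, which are $d_j$-major for $j\ge2$, such that
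\begin{equation}\label{single}
\E_{x,\omega}\Big|\E_{n|\omega}g(x+P_i(n)\be_i)e\Big(\sum_{j\ne i}\theta_jP_j(n)\Big)\Big|\ge\delta^C
\end{equation}
for $g=f_i$. The same argument gives \eqref{single} for $g=\overline{F_i}$, with other constants.

By hypothesis there is such a form with $i=1$ and trivial $\omega$. Linearize the phase in \eqref{single} with $g=\overline{F_1}$. This gives $\alpha\in\T$ and a $1$-bounded function $\phi$ with $|\E F_1f_1^*|\ge\delta^C$, where
\[
f_1^*(y)=\E_{n'}\phi(y-n'\be_1)e(-\alpha n').
\]
So we may replace $f_1$ by $f_1^*$. Now
\[
f_1^*(x+n\be_1)=\E_{n'}\big[\phi(x+(n-n')\be_1)e(\alpha(n-n'))\big]e(-\alpha n),
\]
and $n-n'$ is a function of $\omega=(\zeta_l-\zeta_l')_l$. The bracket can therefore be absorbed into $f_0(x,\omega)$. We obtain a form of type $\{2,\dots,k\}$ and size at least $\delta^C$, with $\xi_1=-\alpha$ and the original functions $f_2,\dots,f_k$.

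Suppose we have reached such a form of type $\{i,\dots,k\}$, with $i\ge2$. By Cauchy--Schwarz and Plancherel in $x_i$, \eqref{single} gives
\[
\sum_\xi\E_{x'}|\hat g(x',\xi)|^2\;\E_\omega\Big|\E_{n|\omega}e\Big(\xi P_i(n)+\sum_{j\ne i}\theta_jP_j(n)\Big)\Big|^2\ge\delta^C.
\]
By Lemma \ref{polyweyl}, at least half of this lower bound comes from $d_i$-major $\xi$. There are at most $\delta^{-C}$ of them, so $\E_{x'}|\hat g(x',\theta)|^2\ge\delta^C$ for one such $\theta$. For $g=f_i$ this is the assertion. For $g=\overline{F_i}$ it shows that $f_i$ can be replaced by an $i$-character, which takes us to a form of type $\{i+1,\dots,k\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
Localize to $G$, apply Proposition \ref{inverse}, pigeonhole in $\theta$ and integrate over $x$. We find that on any system, for $1$-bounded functions,
\begin{equation}\label{invX}
\|\cA_K(f_1,\dots,f_k)\|_1\ge\delta\quad\Longrightarrow\quad\|\E_{0\le y<M_i}e(-\theta y)T_i^yf_i\|_2\ge\delta^C
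\end{equation}
for some $\theta\in\fM_{d_i}(\delta^{-C})$. Put $c_1=1/(2C)$. Let $\epsilon>0$ be small, and let $p\ge4+2/\epsilon$ be a large even integer.

If $R\ge N^{d_i}$, then $f_i=0$. So, replacing $R$ by a small fixed power of itself, we may assume that Theorem B applies on $L^p$ to $\Pi=\Pi^i_{R,RN^{-d_i}}$. We may also assume that $R$ is large. The hypothesis implies $f_i=(1-\Pi)f_i$.

Let $g$ be $1$-bounded. Put $g'=(1-\Pi)g$ and $g''=g'1_{|g'|\le R^{2\epsilon}}$. Since $\|g'\|_p\lesssim R^\epsilon$, we have $\|g'-g''\|_2\lesssim R^{-1}$. For $\theta\in\fM_{d_i}(R/4)$, the spectrum of $g'$ is at distance at least $RN^{-d_i}/4$ from $\theta$. Hence
\[
\|\E_{0\le y<M_i}e(-\theta y)T_i^yg''\|_2\lesssim R^{-1}.
\]
Apply \eqref{invX} to $R^{-2\epsilon}g''$ with $\delta=R^{-c_1}$. It follows that the operator
\[
\cA_K(f_1,\dots,(1-\Pi)f_i,\dots,f_k)
\]
has norm $\lesssim R^{2\epsilon-c_1}$ from $(L^\infty)^k$ to $L^1$.

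Let $\tau=\sum_j1/p_j$ and $q_j=\tau p_j\in(1,\infty)$. By H\"older's inequality, Theorem B and duality, the same operator has norm $\lesssim R^\epsilon$ from $\prod_jL^{q_j}$ to $L^1$. Multilinear interpolation gives the bound $R^{2\epsilon-(1-\tau)c_1}$ on $\prod_jL^{p_j}$. This proves the theorem when $\epsilon$ is small.
\end{proof}

\section{Widening the major arcs}\label{s:width}

We prove Proposition \ref{width}. The difference $\cA_K^{R,2W}-\cA_K^{R,W}$ is a sum of $O(R^{2k})$ terms $\cA_K(f_1,F_2,\dots,F_k)$. In each term there is an index $i\ge2$ with
\[
F_i=(E^i_{\theta_i,2WN^{-d_i}}-E^i_{\theta_i,WN^{-d_i}})f_i.
\]
The other functions are $F_j=E^j_{\theta_j,W_jN^{-d_j}}f_j$ with $W_j\in\{W,2W\}$, and all $\theta_j$ lie in $\cQ_R$.

The periodic function $e(\sum_j\theta_jP_j(n))$ is a combination of at most $R^k$ characters $e(\alpha n)$ with $1$-bounded coefficients. The unitary operators $e(\alpha)T_1$ and $e(-\theta_j)T_j$ are realized by commuting transformations of $X\times\T^k$, acting on the functions $f_j(x)e(z_j)$. So, at the cost of a power of $R$, we may assume that all $\theta_j$ are zero. We must then show
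\begin{equation}\label{goalW}
\mu\Big\{\sup_{K\ge C\log W}|\cA_K(f_1,F_2,\dots,F_k)|>W^{-c}\Big\}\lesssim W^{-c}.
\end{equation}

Let $H=b^{K_0}$ be the least power of $b$ which is at least $W^2$. For $K\ge K_0$ put $N'=N/H$. Write $n=N'u+n_0$, where $u\in vH+\cC_{K_0}$ and $n_0\in\cC_{K-K_0}$. Put
\[
S_j=T_j^{a_j(N')^{d_j}},\qquad F_1=\E_{n_0}T_1^{n_0}f_1.
\]
We have $|P_j(n)-a_j(N'u)^{d_j}|\lesssim N^{d_j}/H$. So \eqref{lip} gives, uniformly on $X$,
\[
\cA_K(f_1,F_2,\dots,F_k)=\E_u\prod_jS_j^{u^{d_j}}F_j+O(W^{-1}).
\]

Set $h_i=F_i$. For $j\ne i$ write
\[
F_j=\E_{0\le y<WH^{d_j}}S_j^yF_j+h_j.
\]
The first term changes by $O(W^{-1})$ under $S_j^{u^{d_j}}$, so it can be taken outside the average in $u$. It remains to estimate
\[
\cA_{K,I}=\E_u\prod_{j\in I}S_j^{u^{d_j}}h_j,\qquad i\in I\subseteq\{1,\dots,k\}.
\]
The bounded functions $h_j=h_{j,K}$ satisfy
\begin{equation}\label{energy}
\sum_{K\ge K_0}\|h_{j,K}\|_2^2\lesssim\log W.
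\end{equation}
For $j=1$ this follows from \eqref{sq}. For $j\ge2$, the symbol producing $h_{j,K}$ from $f_j$ is supported in $\|\xi\|\le2WN^{-d_j}$ and is $O(\min(1,WN^{d_j}\|\xi\|))$, which gives \eqref{energy}. Thus \eqref{goalW} is a consequence of the next lemma, summed over $K$.

\begin{lemma}
There is $c>0$ such that $\mu\{|\cA_{K,I}|>W^{-c}\}\lesssim W^{-c}\sum_{j\in I}\|h_j\|_2^2$.
\end{lemma}

\begin{proof}
Localize with respect to the $S_j$ to the box $\bB=\prod_{j\in I}[0,M_j)$. Here $M_j=C_0H^{d_j}$, with $C_0$ so large that $u^{d_j}\le M_j/10$. Fix $x$ and put
\[
\cE=\sum_{j\in I}\E_{y\in\bB}|h_j(S^yx)|^2.
\]
Call $y\in\bB'$ \emph{bad} if $|\cA_{K,I}(S^yx)|>W^{-c}$. It suffices to show that the bad points have density $\lesssim W^{-c}\cE$, and then to integrate in $x$.

The $S_i$-spectrum of $h_i$ lies in $W/2\le H^{d_i}\|\xi\|\le2|a_i|W$. So $h_i=\fm(S_i)h_i$, where $\fm(\xi)=\psi(H^{d_i}\xi/W)$ and $\psi$ is a fixed smooth function supported in $1/4<|t|<4|a_i|$. This symbol vanishes on the major arcs $\fM_{d_i}(W/4)$ at scale $H$. Its kernel has mass $O(1)$, of which $O(W^{-1})$ lies outside $[-M_i/10,M_i/10]$. Hence we may apply $\fm$ to the localized function on the finite group, with an error $O(W^{-1})$ at the points used by the averages on $\bB'$. Theorem \ref{weyl}, for this group and the monomials $u^{d_j}$, gives $c_1>0$ with
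\[
\E_{y\in\bB'}|\cA_{K,I}(S^yx)|\lesssim W^{-2c_1}.
\]
If $\cE\ge W^{-c_1}$ and $c\le c_1/2$, Markov's inequality finishes the proof.

Suppose now that $\cE<W^{-c_1}$, and put $c_2=c_1/(4k)$. Call a line in the direction $\be_j$ \emph{light} if the mean square of $h_j$ on it is at most $W^{-c_2}$, and \emph{heavy} otherwise. A bad point $y$ satisfies $\E_u|h_j|(y+u^{d_j}\be_j)\gtrsim W^{-c}$ for every $j\in I$.

Let $g$ be the restriction of $|h_j|$ to a light line, and let $\sigma(\xi)=\E_ue(\xi u^{d_j})$. There is $\ell$ with
\[
\sum_{\xi\in\frac1{M_j}\Z/\Z}|\sigma(\xi)|^\ell\lesssim W^{c_2/4}.
\]
This follows from \eqref{linmoment} if $j=1$, and from Lemma \ref{polyweyl} and \eqref{moment} if $j\ge2$. For small $c$, there are therefore $O(W^{c_2/2})$ frequencies with $|\sigma(\xi)|>W^{-2c}$. By Cauchy--Schwarz they contribute $O(W^{-c_2/4})$ to $\E_ug(\cdot+u^{d_j})$ at every point, which is much less than $W^{-c}$. The other frequencies contribute at most $W^{-2c}\|g\|_2$ in $L^2$. By Chebyshev's inequality, the bad points lying on some light line have density $\lesssim W^{-2c}\cE$.

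The heavy lines in each direction have density at most $W^{c_2}\cE$. If $|I|=1$, there are none. If $|I|\ge2$, the Loomis--Whitney inequality shows that the points lying on a heavy line in every direction have density at most
\[
(W^{c_2}\cE)^{|I|/(|I|-1)}\le W^{2c_2}\cE^{1+1/k}\le W^{-2c_2}\cE.\qedhere
\]
\end{proof}

\section{Large denominators and the maximal function}\label{s:height}

We prove Proposition \ref{height}. The plan is to approximate the difference by one fixed operator of small norm, applied to inputs of controlled variation. The next lemma then removes the supremum. It is a multilinear Rademacher--Menshov inequality; compare \cite{KMT,KMPWW}. Its times are chosen separately on each block of an orbit, so that the number of scales does not enter.

\begin{lemma}\label{RM}
Let $2\le p_j<\infty$ and $\sum_j1/p_j\le1$. Let $F_1$ take values in a finite-dimensional space $\ell^2$, with coordinates $F_{1,\beta}$, and let $F_2,\dots,F_k$ be scalar. Consider a finite sum
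\[
\cB(F_1,\dots,F_k)=\sum_\iota c_\iota\,T^{y_{\iota,1}}F_{1,\beta_\iota}\prod_{j\ge2}T^{y_{\iota,j}}F_j,\qquad|y_{\iota,j}|_\infty\le L,\quad\sum_\iota|c_\iota|\le\Sigma.
\]
Suppose that $\|\cB(F_1,\dots,F_k)\|_1\le\gamma\prod_j\|F_j\|_{p_j}$ on every system. Then for $2<\rho\le3$ and $0<\lambda<1/2$,
\[
\Big\|\sup_K|\cB(F_{1,K},\dots,F_{k,K})|\Big\|_1\lesssim\Big(\gamma\lambda^{k(1-\rho/2)}\log^k\frac L\lambda+\Sigma\lambda\Big)\prod_j\|V^\rho(F_{j,K})\|_{p_j}.
\]
\end{lemma}

\begin{proof}
We may assume that $K$ ranges over a finite set. Put $V_j=V^\rho(F_{j,K})$. At each point, define $\tilde F_{j,K}$ by starting from the first value of $F_{j,K}$ and updating it only when the current value differs from it by more than $\lambda V_j$. There are at most $\lambda^{-\rho}$ updates. By H\"older's inequality,
\[
|F_{j,K}-\tilde F_{j,K}|\le\lambda V_j,\qquad V^2(\tilde F_{j,K})\lesssim\lambda^{1-\rho/2}V_j.
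\]
Replacing each $F_{j,K}$ by $\tilde F_{j,K}$ produces the error term $\Sigma\lambda$.

Localize to the box $[0,8L)^k$, and fix $x$. On this box the tuple $(\tilde F_{j,K})_j$ changes at most $J=k(8L)^k\lambda^{-\rho}$ times. Number its successive values $1,2,\dots$, and assign the value $0$ to the index $0$. Each $\tilde F_{j,K}$ is then a sum of increments $\delta_{j,I}$ over dyadic intervals $I$ of indices, with at most one interval of each of $O(\log J)$ lengths.

Fix one length for each $j$. By Khintchine's inequality, with independent signs for each $j$,
\[
\max_{I_1,\dots,I_k}|\cB(\delta_{1,I_1},\dots,\delta_{k,I_k})|\lesssim\E_\pm\Big|\cB\Big(\sum_I\pm\delta_{1,I},\dots,\sum_I\pm\delta_{k,I}\Big)\Big|.
\]
By the hypothesis on the finite group and Khintchine's inequality again, the $L^1$ norm of the right side is $\lesssim\gamma\prod_j\|V^2(\tilde F_{j,K})\|_{p_j}$, with norms taken on the box. Sum over the lengths, integrate in $x$, and use H\"older's inequality.
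\end{proof}

Fix a small $\epsilon<\kappa$, and put $K_*=2\lceil R^\epsilon\rceil$ and $N_*=b^{K_*}$. Let $K_0$ be the least integer with $b^{K_0}\ge R^{10k}W$. For large $R$, every $K\ge R^\kappa$ satisfies $K\ge2K_*$, and $K_0\le K_*$.

Condition on the top $K_0$ digits of $n$. Thus we fix $u\in vb^{K_0}+\cC_{K_0}$ and write
\[
n=n_0+n_1,\qquad n_0\in\cC_{K_*},\qquad n_1\in ub^{K-K_0}+N_*\cC_{K-K_0-K_*}.
\]
The range of $u$ does not depend on $K$. So it suffices to bound $\|\sup_K|\mathcal D_K|\|_1$ uniformly in $u$, where $\mathcal D_K$ is the corresponding conditional average in $\cA_K^{2R,W}-\cA_K^{R,W}$.

\subsection*{The nonlinear inputs}
For $j\ge2$ put $s_{j,K}=P_j(ub^{K-K_0})$ and
\[
F_{j,K}=\sum_{\theta\in\cQ_{2R}}e(-\theta s_{j,K})T_j^{s_{j,K}}E^j_{\theta,WN^{-d_j}}f_j.
\]
Let $\ve_j=N_*^{-d_j-1}$ and $E^j_\theta=E^j_{\theta,\ve_j}$. Since $WN^{-d_j}\le\ve_j/2$, the function $E^j_\theta F_{j,K}$ is exactly the summand with index $\theta$. We have $|P_j(n)-s_{j,K}|\lesssim N^{d_j}b^{-K_0}$. So \eqref{lip} gives, uniformly on $X$,
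\begin{equation}\label{DK}
\mathcal D_K=\sum_{\theta\in\Theta}\E_n\Big[e\Big(\sum_{j\ge2}\theta_jP_j(n)\Big)T_1^nf_1\Big]\prod_{j\ge2}E^j_{\theta_j}F_{j,K}+O(R^{-1}),
\end{equation}
where $\Theta=\cQ_{2R}^{k-1}\setminus\cQ_R^{k-1}$.

\begin{lemma}\label{var}
For $p=4k$, $\rho>2$ and $j\ge2$, we have $\|V^\rho(F_{j,K}:K\ge R^\kappa)\|_p\lesssim R^\epsilon$.
\end{lemma}

\begin{proof}
Write $d=d_j$, $\fm_K^0(\xi)=\eta(N^d\xi/W)$ and $\fm_K(\xi)=e(s_{j,K}\xi)\fm^0_K(\xi)$. The symbol producing $F_{j,K}$ is $\sum_{\theta\in\cQ_{2R}}\fm_K(\xi-\theta)$. For any coefficients $|c_K|\le1$,
\begin{equation}\label{shift}
\Big\|\sum_Kc_K(\fm_K-\fm_K^0)\Big\|_{M_p}+\Big\|\sum_Kc_K(\fm_{K+1}^0-\fm_K^0)\Big\|_{M_p}\lesssim\log W.
\end{equation}
The second multiplier satisfies Mikhlin's condition. The first is $O(\log W)$ pointwise, because $|s_{j,K}|\lesssim N^d$. The kernel $\Phi_K$ of $\fm_K-\fm_K^0$ satisfies
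\[
\int_{|y|>2|z|}|\Phi_K(y-z)-\Phi_K(y)|\,dy\lesssim\min(1,WN^{-d}|z|,N^d/|z|).
\]
These bounds sum to $O(\log W)$, so H\"ormander's theorem gives \eqref{shift}.

First consider $K\le CR$. Apart from the initial term, the $2$-variation is bounded by $O(\log R)$ square functions, each formed from the increments over dyadic intervals of one length (see \cite{LL}). By Khintchine's inequality, \eqref{shift} and Theorem B, each of these and the initial term have norm $\lesssim R^{\epsilon/2}\log W$.

Now let $K\ge CR$, with $C$ large, and let $Q=\operatorname{lcm}(1,\dots,2R)\le9^R$. Put $f'=\Pi^j_{2R,10^{-R}}f_j$. Then $\|f'\|_p\lesssim R^{\epsilon/2}$ by Theorem B. Comparing symbols shows that $F_{j,K}$ is obtained from $f'$ by applying the symbol $\fm_K(\xi/Q)$ to the transformation $T_j^Q$. With $\fm_K^0$ in place of $\fm_K$, these are smooth ergodic averages. Their $\rho$-variation is bounded on $L^p$ by the variational ergodic theorem \cite{Bou,JKRW} and summation by parts. The differences have square function $\lesssim\log W\,\|f'\|_p$, by \eqref{shift}, Khintchine's inequality and transference.
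\end{proof}

\subsection*{The linear input}
Expand
\[
e\Big(\sum_{j\ge2}\theta_jP_j(n)\Big)=\sum_\alpha\gamma(\theta,\alpha)e(\alpha n),
\]
where $\alpha\in\cQ_{(2R)^k}$ and $\sum_\alpha|\gamma(\theta,\alpha)|\le(2R)^k$. Each $\alpha$ is the sum of a rational $\beta=\beta(\alpha)\in\cQ_{(2R)^k}$ with denominator coprime to $b$ and a multiple of $b^{-K_*/2}$. Put $L_\alpha=\E_{n_0}e(\alpha n_0)T_1^{n_0}$. Since $N_*$ divides $n_1$,
\[
\E_ne(\alpha n)T_1^nf_1=L_\alpha\E_{n_1}e(\beta n_1)T_1^{n_1}f_1.
\]
Define
\[
\Gamma_\beta=\Big\{\xi\in\T:\sum_{K_*/2\le l<K_*}\|b^l(\xi+\beta)\|^2\le\log^2R\Big\}.
\]
By \eqref{phi}, the symbol of $L_\alpha$ is at most $e^{-c\log^2R}$ outside $\Gamma_{\beta(\alpha)}$.

The sets $\Gamma_\beta$ are pairwise disjoint. Indeed, for $\beta\ne\beta'$ we have $\|b^l(\beta-\beta')\|\ge(2R)^{-2k}$ for all $l$. So this quantity exceeds $1/(2b)$ at least once in every $C\log R$ consecutive values of $l$. The sum of its squares over $K_*/2\le l<K_*$ is therefore $\gtrsim K_*/\log R$, which exceeds $4\log^2R$.

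Let $F_{1,K}$ be the vector with coordinates
\[
F_{1,K,\beta}=\E_{n_1}e(\beta n_1)T_1^{n_1}1_{\Gamma_\beta}(T_1)f_1.
\]
Apply Lemma \ref{linear} to $T_1^{N_*}$, and sum the squares over $\beta$. By disjointness,
\begin{equation}\label{var1}
\|V^\rho(F_{1,K})\|_2\lesssim\log R.
\end{equation}
The same lemma, applied to $L_\alpha(1-1_{\Gamma_\beta}(T_1))f_1$, controls the part of $f_1$ outside $\Gamma_\beta$. Thus \eqref{DK} gives
\begin{equation}\label{DB}
\Big\|\sup_K|\mathcal D_K-\cB(F_{1,K},\dots,F_{k,K})|\Big\|_1\lesssim R^{-1},
\end{equation}
where
\[
\cB(F_1,\dots,F_k)=\sum_{\theta\in\Theta}\sum_\alpha\gamma(\theta,\alpha)\,L_\alpha F_{1,\beta(\alpha)}\prod_{j\ge2}E^j_{\theta_j}F_j.
\]
This operator does not depend on $K$.

\subsection*{The norm of $\cB$}
We claim that on every system
\begin{equation}\label{Bnorm}
\|\cB(F_1,\dots,F_k)\|_1\lesssim R^{-c_1}\|F_1\|_{L^2(\ell^2)}\prod_{j\ge2}\|F_j\|_{4k},
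\end{equation}
with $c_1>0$ independent of $\epsilon$. Normalize the norms on the right to be $1$. Put $g=\sum_\beta1_{\Gamma_\beta}(T_1)F_{1,\beta}$, so that $\|g\|_2\le1$. The function $F_{1,\beta}-g$ has no spectrum in $\Gamma_\beta$. So we can replace every $F_{1,\beta}$ by $g$, with total error $O(R^Ce^{-c\log^2R})$. By \eqref{lip}, we can also replace $e(\theta_jP_j(n_0))E^j_{\theta_j}$ by $T_j^{P_j(n_0)}E^j_{\theta_j}$, with total error $O(R^C/N_*)$. What remains is
\[
\cA_{K_*}(g,\Pi^2_{2R,\ve_2}F_2,\dots,\Pi^k_{2R,\ve_k}F_k)-\cA_{K_*}(g,\Pi^2_{R,\ve_2}F_2,\dots,\Pi^k_{R,\ve_k}F_k),
\]
where the averages are taken with $v=0$. This is a sum of $k-1$ terms, each containing one input $(\Pi^i_{2R,\ve_i}-\Pi^i_{R,\ve_i})F_i$. The spectrum of that input avoids $\fM_{d_i}(R)$ at scale $N_*$. Theorem \ref{weyl} and Theorem B now give \eqref{Bnorm}.

Finally, truncate the kernels of the operators $E^j_\theta$ to $|y|\le L=N_*^{d_k+2}$. This changes each kernel by $O(1/N_*)$ in $\ell^1$, so \eqref{DB} and \eqref{Bnorm} remain true. Lemma \ref{RM} now applies with $p_1=2$, $p_j=4k$ for $j\ge2$, $\Sigma\lesssim R^{3k}$ and $\log L\lesssim R^\epsilon$. Take $\lambda=R^{-3k-1}$, and take $\rho$ so close to $2$ that $\lambda^{k(1-\rho/2)}\le R^\epsilon$. With Lemma \ref{var} and \eqref{var1}, we obtain
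\[
\Big\|\sup_{K\ge R^\kappa}|\mathcal D_K|\Big\|_1\lesssim(R^{-c_1}+R^{-1})R^{(2k+1)\epsilon}.
\]
For small $\epsilon$ this proves Proposition \ref{height}, and the proof of Theorem \ref{main} is complete.

\end{document}
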